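\documentclass[11pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introTheorem}{Theorem}
\newtheorem{introCorollary}[introTheorem]{Corollary}
\renewcommand{\theintroTheorem}{\Alph{introTheorem}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\ca}{\check{\alpha}}
\newcommand{\cb}{\check{\beta}}

\title{Weyl chambers, partitions and the Koszul property}
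\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given a crystallographic reduced root system, we study the partitions of an element of the root lattice into lattice points of polytopes whose edges are parallel to roots. These polytopes correspond to the nef line bundles on the toric variety of the Weyl chambers. We prove that the section ring of every ample line bundle on this variety is Koszul, and that the module of sections of every nef line bundle has a linear resolution over it. This settles the conjectures of Oda, Sturmfels and B\o gvad for these varieties, and answers a question of Gashi and Schedler. We also prove that a line bundle of degree at least $p$ on all invariant curves has property $(N_p)$, whatever the rank. The proofs are uniform in the type.
\end{abstract}

\section{Introduction}

Let $\Phi$ be a crystallographic reduced root system of rank $\ell$ in the Euclidean space $E$, with root lattice $R$. We call \emph{$\Phi$--polytope} a polytope in $E$ whose edges are parallel to roots, and we say that it is a \emph{lattice} $\Phi$--polytope if its vertices are in $R$. A \emph{partition} of $\gamma\in R$ with respect to polytopes $P_0,\ldots,P_r$ is an expression $\gamma=\gamma_0+\cdots+\gamma_r$ with $\gamma_i\in P_i\cap R$.

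The first example is the convex hull $\mathcal P_\Phi$ of the roots. Chiriv\`\i's formula for the length map \cite{chirivi} says that each lattice point of $r\mathcal P_\Phi$ is a sum of at most $r$ roots, and its proof is tied to the normality of the toric varieties of the faces of $\mathcal P_\Phi$. Our aim is to treat general $\Phi$--polytopes, and to describe the relations among partitions and all their higher syzygies, besides their existence.

The natural setting is the smooth complex projective toric variety $X$ with character lattice $R$ whose fan is given by the Weyl chambers \cite{procesi}. The nef line bundles on $X$ come from the lattice $\Phi$--polytopes, and the ample ones come from those having a distinct vertex for each chamber. For line bundles $\cL$ and $\cN$ let
$$
S(\cL)\doteq\bigoplus_{t\geq0}H^0(X,\cL^t),\qquad S(\cL,\cN)\doteq\bigoplus_{t\geq0}H^0(X,\cN\otimes\cL^t).
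$$
A graded $S(\cL)$--module has a \emph{linear resolution} if it has a free resolution whose $i$--th term is generated in degree $i$ for all $i\geq0$. The ring $S(\cL)$ is \emph{Koszul} if $\C$ has a linear resolution. Our main result is the following.

\begin{introTheorem}\label{thm_koszul}
Let $\cL$ be any ample line bundle on $X$. Then $S(\cL)$ is Koszul. Moreover, for any nef line bundle $\cN$, the $S(\cL)$--module $S(\cL,\cN)$ has a linear resolution.
\end{introTheorem}

The first steps of these resolutions have an elementary meaning. An \emph{exchange} replaces two summands of a partition by two lattice points of the same two polytopes with the same sum.

\begin{introCorollary}\label{cor_partitions}
Let $N$ and $P$ be lattice $\Phi$--polytopes, with $P$ ample, and let $r\geq1$. Every $\gamma\in(N+rP)\cap R$ has a partition with respect to $N,P,\ldots,P$ ($r$ copies of $P$), and any two such partitions are joined by a sequence of exchanges.
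\end{introCorollary}

Ampleness cannot be dropped. In type $\mathsf B_2$ the sum of the segments $[0,\epsilon_1+\epsilon_2]$ and $[0,\epsilon_1-\epsilon_2]$ contains $\epsilon_1$, which has no partition. In type $\mathsf G_2$ three short roots with sum zero span a $\Phi$--polytope whose ring is a cubic hypersurface.

Three well known conjectures concern an ample line bundle $\cL$ on an arbitrary smooth projective toric variety. The strongest form of Oda's conjecture \cite{oda} says that $H^0(\cL)\otimes H^0(\cN)\to H^0(\cL\otimes\cN)$ is surjective for $\cN$ nef. Sturmfels' conjecture \cite[Conjecture 13.19]{sturmfels} says that a projectively normal embedding by $\cL$ has an ideal generated by quadrics. The conjecture named after B\o gvad \cite{bogvad} says that $S(\cL)$ is Koszul. Theorem \ref{thm_koszul} proves all three for the varieties of Weyl chambers. We do not settle them for arbitrary smooth toric varieties; see \cite{cll} for a recent account and for the case of combinatorial products of simplices.

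The closest earlier work is by Gashi and Schedler \cite{gs}. They prove projective normality and quadratic generation on $X$ for the \emph{special} ample line bundles, those for which the vertex attached to each chamber lies in that chamber, and they ask whether these rings are Koszul. (For projective normality in type $\mathsf A$ they refer to Howard.) They also show that, apart from the types $\mathsf A_1$, $\mathsf A_2$, $\mathsf A_3$ and $\mathsf B_2$, one cannot use the diagonal splittings by which Payne \cite{payne} treats polytopes with facets orthogonal to classical roots. Theorem \ref{thm_koszul} answers their question and removes the hypothesis of speciality.

Our method also gives syzygies over the polynomial ring. Recall that $\cL$ has property $(N_p)$ if $S(\cL)$ is a quotient of $\operatorname{Sym}H^0(X,\cL)$ and the $i$--th term of its minimal resolution over this ring is generated in degree $i+1$ for $1\leq i\leq p$.

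\begin{introTheorem}\label{thm_Np}
Let $p\geq1$. If $\cL$ has degree at least $p$ on every torus invariant curve of $X$, then $\cL$ has property $(N_p)$.
\end{introTheorem}

The general results for an ample $\cL$ on a toric variety depend on the dimension: $S(\cL^\ell)$ is Koszul \cite{bgt} and $\cL^{\ell-1+p}$ has property $(N_p)$ \cite{hss}. The bound in Theorem \ref{thm_Np} does not depend on $\ell$, and it has the right order in $p$. Indeed in type $\mathsf A_2$ the hexagon with edges of length $d$ fails $(N_{6d-2})$, by the sharp criterion for surfaces recalled in \cite{hss}.

Every ample polytope has the zonotope $Z=\sum_{\alpha>0}[0,\alpha]$ as a Minkowski summand, and our proof rests on two facts about $Z$. The first is that the translates of $Z$ by the lattice points of a lattice $\Phi$--polytope $N$ cover $N+Z$. The second is that the lattice points common to two \emph{real} translates of $Z$ are connected by root steps. Here we use a lemma of Chiriv\`\i, Kumar and Maffei \cite{ckm} and the minimal partitions in positive roots considered in \cite{chirivi}. The resolution of the diagonal of Hanlon, Hicks and Lazarev \cite{hhl} then turns these two facts into the vanishing of infinitely many cohomology groups.

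Some further ideas are borrowed. Iterated kernel bundles are used for the Koszul property in \cite{pareschi}. Our notion of positivity, and its stability under tensor products, are modelled on Arapura's Frobenius amplitude \cite{arapura} and on the work of Pareschi and Popa on abelian varieties \cite{pp}. Our use of the pencils attached to the segments $[0,\alpha]$ is in the spirit of the multigraded regularity of \cite{hss} and \cite{hering}, which suffices for the powers of the line bundle of $Z$.

Section \ref{sec_notation} contains the notation, and Section \ref{sec_toric} recalls what we need about $X$. The two facts about $Z$ are proved in Sections \ref{sec_faces} and \ref{sec_adjacency}. In Section \ref{sec_kernel} we construct a class of complexes that is stable under taking twisted kernels. The results stated above are proved in Section \ref{sec_application}.

\section{Root system notation}\label{sec_notation}

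We denote the scalar product of $E$ by $(\cdot,\cdot)$ and the Weyl group by $W$; the root system may be reducible. We fix a positive system $\Phi^+$ with basis $\Delta$. We write $\ca=2\alpha/(\alpha,\alpha)$ for the coroot of $\alpha$, and $\rho$ for half the sum of the positive roots. For $u,v\in E$, the inequality $u\leq v$ means that $v-u$ is a non--negative \emph{real} combination of $\Delta$. The \emph{height} is the linear function equal to $1$ on $\Delta$. For $\alpha\in\Phi^+$ we set
$$
Z\doteq\sum_{\beta\in\Phi^+}[0,\beta],\qquad Z_\alpha\doteq\sum_{\beta\in\Phi^+\setminus\{\alpha\}}[0,\beta],\qquad K\doteq Z-\rho .
$$
The polytope $K$ is the convex hull of $W\rho$; in particular $u\leq\rho$ for all $u\in K$.

The irreducible representation of highest weight $\rho$ has character $e^{-\rho}\prod_{\beta>0}(1+e^\beta)$, and its set of weights is $K\cap(\rho+R)$. Hence
\begin{equation}\label{eq_distinct}
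\text{every element of $Z\cap R$ is a sum of distinct positive roots.}
\end{equation}

\section{The toric variety of the Weyl chambers}\label{sec_toric}

We refer to \cite{cls} for the standard facts in this section. Let $\Omega$ be the set of $W$--conjugates of the fundamental coweights, and let $D_\lambda$, $\lambda\in\Omega$, be the invariant prime divisor of $X$ attached to the ray of $-\lambda$. A polytope $P$ is a $\Phi$--polytope if and only if its support function $h_P(\lambda)=\max_{u\in P}(\lambda,u)$ is linear on each chamber. For a $\Phi$--polytope with rational vertices we set
$$
\cO(P)\doteq\cO_X\Big(\sum_{\lambda\in\Omega}\lfloor h_P(\lambda)\rfloor D_\lambda\Big),
$$
regarded as a sheaf of rational functions. Its global sections have as a basis the characters $t^\gamma$, $\gamma\in P\cap R$. If $Q$ is a lattice $\Phi$--polytope then $\cO(P+Q)=\cO(P)\otimes\cO(Q)$. A line bundle is nef if and only if it is globally generated, if and only if it is isomorphic to $\cO(Q)$ for such a $Q$. Nef line bundles have no higher cohomology.

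Let $\cZ\doteq\cO(Z)$, $\cZ_\alpha\doteq\cO(Z_\alpha)$ and $\cB_\alpha\doteq\cO([0,\alpha])$. The invariant curves correspond to the walls of the chambers. The bundle $\cB_\alpha$ has degree $1$ on the curves of the walls orthogonal to $\alpha$ and degree $0$ on the others. So $\cZ$ has degree $1$ on all of them, and we obtain:
\begin{equation}\label{eq_summand}
\text{$\cL$ has degree at least $p$ on all invariant curves}\iff\text{$\cL\otimes\cZ^{-p}$ is nef.}
\end{equation}
In particular the ample line bundles are the products of $\cZ$ by a nef line bundle. The two sections $1$, $t^\alpha$ of $\cB_\alpha$ give an exact sequence
\begin{equation}\label{eq_pencil}
0\longrightarrow\cB_\alpha^{-1}\longrightarrow\cO_X^{\oplus2}\longrightarrow\cB_\alpha\longrightarrow0 .
\end{equation}

For a rational point $a\in E$ let $\Theta_a\doteq\cO(\{a\})$; these are the \emph{Thomsen line bundles}. Let $\varphi_m:X\to X$ be the finite morphism extending the $m$--th power map of the torus. For a lattice $\Phi$--polytope $Q$ we have \cite{thomsen}
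$$
\varphi_{m*}\cO(Q)\simeq\bigoplus_{a\in\frac1mR/R}\cO\big(\tfrac1mQ+a\big).
$$
So the Thomsen line bundles are the line bundle summands of the sheaves $\varphi_{m*}\cO_X$. It also follows that $\cO(P)$ has no higher cohomology for any rational $\Phi$--polytope $P$.

\begin{remark}\label{rem_test}
Let $C$ be a bounded complex whose terms are direct sums of sheaves $\cO(Q_j)$, with $Q_j$ lattice $\Phi$--polytopes, and whose differentials are combinations of the inclusions $\cO(Q_j)\subseteq\cO(Q_k)$ for $Q_j\subseteq Q_k$. For $x\in E$ let $C_x$ be the complex of vector spaces with one basis vector for each $Q_j$ containing $x$, and with the same matrices. The terms of $C\otimes\Theta_a$ have no higher cohomology, hence
$$
\RG(X,C\otimes\Theta_a)\simeq\bigoplus_{\gamma\in R}C_{\gamma-a}.
$$
\end{remark}

The following result holds for every smooth toric variety.

\begin{proposition}[Hanlon--Hicks--Lazarev {\cite[\S1.1]{hhl}}]\label{prop_hhl}
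The structure sheaf of the diagonal of $X\times X$ has a finite left resolution by finite direct sums of line bundles $\Theta_a\boxtimes\Theta_b$.
\end{proposition}

\section{Preliminary results about faces and partitions}\label{sec_faces}

We begin with the covering property of $Z$. We need it also with one segment removed.

\begin{lemma}\label{lem_cover}
Let $N$ be a lattice $\Phi$--polytope and let $\alpha\in\Phi^+$.
\begin{itemize}
\item[(i)] $N+Z_\alpha$ is the union of the sets $J+Z_\alpha$, where $J$ ranges over the lattice points of $N$ and the segments $[y,y+\alpha]\subseteq N$ with $y\in R$.
\item[(ii)] $N+Z=(N\cap R)+Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $x\in N+Z_\alpha$ as $x=q+\sum_{\beta\neq\alpha}z_\beta\beta$, with $0\leq z_\beta\leq1$ and with $q$ in a face $F$ of $N$ of the least possible dimension. Let $U$ be the span of the positive roots different from $\alpha$ that are parallel to $F$, and choose a basis $\beta_1,\ldots,\beta_r$ of $U$ among these roots. Consider the parallelepiped
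$$
\Pi\doteq\Big\{q+\sum_is_i\beta_i\ \Big|\ z_{\beta_i}-1\leq s_i\leq z_{\beta_i}\Big\}.
$$
It contains $q$, it lies in the affine span of $F$, and $x-\Pi\subseteq Z_\alpha$. By minimality $\Pi$ does not meet the relative boundary of $F$, so $\Pi\subseteq F$.

Let $v$ be a vertex of $F$. The span of $F-v$ is generated by edge directions, so it is $U$ or $U\oplus\R\alpha$. In the first case $\Pi$ contains a point of $v+\sum_i\Z\beta_i$, and we take this point as $J$.

In the second case each edge of $F$ is parallel to $U$ or to $\alpha$. The hyperplanes orthogonal to these edges define a product fan in the dual of $U\oplus\R\alpha$, and the support function of $F$ is linear on its cones. So this function is a sum of functions on the two factors. It follows that $F=v+F'+I$, where $F'\subset U$ is a polytope with vertex $0$ and $I\subset\R\alpha$ is a segment with endpoint $0$. Since $v+I$ is an edge of $N$ and $\alpha$ is primitive in $R$, the endpoints of $I$ are in $\Z\alpha$. Now $\Pi$ contains a point $q'=v+u+s\alpha$ with $u\in\sum_i\Z\beta_i$. As $q'\in F$, we have $q'\in v+u+I\subseteq F$. Hence $q'$ lies on a segment $J=[y,y+\alpha]\subseteq N$ with $y\in R$, and $x\in J+Z_\alpha$.

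(ii) Add $[0,\alpha]$ to both sides in (i), and use $[y,y+\alpha]+[0,\alpha]=\{y,y+\alpha\}+[0,\alpha]$.
\end{proof}

\begin{proposition}\label{prop_partition}
Let $N$, $N'$ be lattice $\Phi$--polytopes and let $P=Z_\alpha+N'$. Then
$$
(N+P)\cap R=(N\cap R)+(P\cap R).
$$
\end{proposition}

\begin{proof}
Let $\gamma\in(N+P)\cap R$. By Lemma \ref{lem_cover}(i) we have $\gamma\in J+P$ for some $J$ as in that lemma. If $J$ is a point we are done. If $J=[y,y+\alpha]$ then $\gamma-y\in N'+Z$, so Lemma \ref{lem_cover}(ii) gives $\gamma-y=y'+z$ with $y'\in N'\cap R$ and $z\in Z\cap R$. By (\ref{eq_distinct}) either $z$ or $z-\alpha$ is in $Z_\alpha$. Hence either $\gamma-y$ or $\gamma-(y+\alpha)$ is in $P$.
\end{proof}

\begin{remark}
Lemma \ref{lem_cover} and (\ref{eq_summand}) use only that the positive roots are primitive normal vectors of the hyperplanes cutting out the fan. So the multiplication of sections of an ample and a nef line bundle is surjective on the toric variety, smooth or not, of any essential rational arrangement of linear hyperplanes.
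\end{remark}

We close this section by rounding the translates of $Z$.

\begin{lemma}\label{lem_round}
For any rational $a\in E$ we have $\cZ\otimes\Theta_a=\cO(N)$ for a lattice $\Phi$--polytope $N$ with $N\cap R=(a+Z)\cap R$.
\end{lemma}

\begin{proof}
We have $\cZ\otimes\Theta_a=\cO(a+Z)$, and it suffices to show that this bundle is generated by its sections at each torus fixed point. Take a chamber, with simple roots $\delta_1,\ldots,\delta_\ell$ and dual basis $\lambda_1,\ldots,\lambda_\ell\in\Omega$. Let $v$ be the vertex of $a+Z$ at which all the $\lambda_i$ are maximal. Then $a+Z$ contains $v-\sum_i[0,\delta_i]$, so it contains the lattice point $y=\sum_i\lfloor(\lambda_i,v)\rfloor\delta_i$. Since $(\lambda_i,y)=\lfloor h_{a+Z}(\lambda_i)\rfloor$ for all $i$, the section $t^y$ does not vanish at the fixed point where the divisors $D_{\lambda_i}$ meet.
\end{proof}

\section{The adjacency relation}\label{sec_adjacency}

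We say that two points of $E$ are \emph{adjacent} if their difference is a root. We shall often use the following observation:
\begin{equation}\label{eq_string}
\text{if $u\in K$, $\beta\in\Phi$ and $(u,\cb)\geq1$, then $u-\beta\in K$.}
\end{equation}
Indeed $u-\beta$ lies on the segment joining $u$ and $s_\beta u$. The next lemma is the real form of a result of \cite{ckm}; we include the short proof.

\begin{lemma}\label{lem_ckm}
If $u\leq\rho$ and $(u,\ca)\geq-1$ for all $\alpha\in\Delta$, then $u\in K$.
\end{lemma}

\begin{proof}
Write $\rho-u=\sum_{\alpha\in\Delta}t_\alpha\alpha$. The hypotheses are $t_\alpha\geq0$ and $(\rho-u,\ca)\leq2$ for $\alpha\in\Delta$. They define a bounded set, since $u+\rho$ is dominant and so $-\rho\leq u\leq\rho$. It therefore suffices to consider a vertex $u$ of this set.

The two inequalities attached to $\alpha$ cannot both be equalities, because $t_\alpha=0$ implies $(\rho-u,\ca)\leq0$. So at a vertex exactly one of them is an equality, for each $\alpha$. Thus there is $A\subseteq\Delta$ such that $\rho-u$ is in the span of $A$ and $(\rho-u,\ca)=2$ for $\alpha\in A$. Then $\rho-u$ is the sum of the positive roots in the span of $A$. Hence $u=w_A\rho\in K$, where $w_A$ is the longest element of the parabolic subgroup of $A$.
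\end{proof}

\begin{proposition}\label{prop_connected}
For any $a,x\in E$, any two points of $R\cap(a+Z)\cap(x-Z)$ are joined by a path of adjacent points in this set.
\end{proposition}

\begin{proof}
After a translation by $-a-\rho$ the set becomes
$$
V\doteq\{u\in\Lambda\mid u\in K,\ c-u\in K\},
$$
where $\Lambda$ is a coset of $R$ and $c=x-a-2\rho$. We prove the claim for any coset $\Lambda$ and any $c\in E$. Using the action of $W$ we may assume that $c$ is dominant.

Let $f(u)\doteq(c-u,c-u)$. For any root $\beta$ we have
$$
f(u+\beta)-f(u)=(\beta,\beta)\big(1-(c-u,\cb)\big).
$$
A \emph{move} takes $u\in V$ to an adjacent point $u+\beta\in K$ such that either $f$ decreases, or $f$ is unchanged and the height increases. In both cases $(c-u,\cb)\geq1$, so $c-u-\beta\in K$ by (\ref{eq_string}) and $u+\beta\in V$. Since $V$ is finite, from any point of $V$ a sequence of moves leads to a \emph{terminal} point, one admitting no move. It suffices to show that there is at most one terminal point.

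We claim that a terminal point $u$ has the following properties, for all $\beta\in\Phi^+$:
\begin{itemize}
\item[(a)] $(u,\cb)>-1$;
\item[(b)] $(c-u,\cb)\geq-1$;
\item[(c)] if $u+\beta\leq\rho$ then $(c-u,\cb)<1$.
\end{itemize}
If (a) fails then $u+\beta\in K$ by (\ref{eq_string}), and $(c-u,\cb)\geq1$ since $c$ is dominant; so $u\mapsto u+\beta$ is a move. If (b) fails then $(u,\cb)>1$, so $u-\beta\in K$, and $f(u-\beta)<f(u)$; again we have a move.

Suppose that (c) fails. Among the positive roots $\beta$ with $u+\beta\leq\rho$ and $f(u+\beta)\leq f(u)$ choose one of maximal height, and write $\rho-u-\beta=\sum_{\alpha\in\Delta}t_\alpha\alpha$. Assume that $(u+\beta,\ca)<-1$ for some $\alpha\in\Delta$. By (a) we have $(\beta,\ca)<0$, so $\beta+\alpha$ is a positive root. From $(u+\beta,\ca)\geq1-2t_\alpha$ we get $t_\alpha>1$, so $u+\beta+\alpha\leq\rho$. Finally $(c-u-\beta,\ca)>1$, so $f(u+\beta+\alpha)<f(u+\beta)$. This contradicts the choice of $\beta$. Hence Lemma \ref{lem_ckm} applies to $u+\beta$, and $u\mapsto u+\beta$ is a move. This contradiction proves (c).

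Now let $u$, $u'$ be terminal. Write $u'-u=\gamma_+-\gamma_-$, where $\gamma_+$ and $\gamma_-$ are sums of simple roots with disjoint supports. Suppose $\gamma_+\neq0$, and let $\gamma_+=\beta_1+\cdots+\beta_r$ be a partition in positive roots of minimal size. Then $(\beta_i,\beta_j)\geq0$ for all $i,j$, since otherwise $\beta_i+\beta_j$ would be a root. Moreover $(\gamma_-,\beta_1)\leq0$, since the supports are disjoint. Therefore
$$
(u'-u,\cb_1)\geq2 .
$$
The point $u+\gamma_+$ is the coordinatewise maximum of $u$ and $u'$ in the basis $\Delta$, so $u+\beta_1\leq u+\gamma_+\leq\rho$. By (c) we have $(c-u,\cb_1)<1$. Hence $(c-u',\cb_1)<-1$, which contradicts (b) for $u'$. So $\gamma_+=0$, and by symmetry $\gamma_-=0$.
\end{proof}

\section{Positive complexes and kernel bundles}\label{sec_kernel}

We work in the bounded derived category of coherent sheaves on $X$, with derived tensor products. For a collection $\mathfrak S$ of objects, $\langle\mathfrak S\rangle$ is the smallest class containing $\mathfrak S$ and $0$ that is closed under isomorphisms, extensions, direct summands and the shift $[1]$. We stress that the shift $[-1]$ is not allowed. An exact functor $T$ maps $\langle\mathfrak S\rangle$ into $\langle T\mathfrak S\rangle$. A bounded complex with term $F_i$ in cohomological degree $-i$ belongs to the class generated by the objects $F_i[i]$.

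We say that $F$ is \emph{acyclic} if $H^i(X,F)=0$ for all $i>0$, and that $F$ is \emph{positive} if $F\otimes\Theta_a$ is acyclic for all $a$. Both properties pass from $\mathfrak S$ to $\langle\mathfrak S\rangle$, and a positive object is acyclic. If $F$ is acyclic then $\RG(F)\otimes G\in\langle G\rangle$ for any $G$.

\begin{lemma}\label{lem_positive}
\begin{itemize}
\item[(i)] Nef line bundles are positive, and so are the objects $\cB_\alpha^{-1}[1]$.
\item[(ii)] A positive object belongs to the class generated by the Thomsen line bundles.
\item[(iii)] A tensor product of positive objects is positive.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For a lattice $\Phi$--polytope $Q$, the bundle $\cO(Q)\otimes\Theta_a=\cO(Q+a)$ has no higher cohomology. By (\ref{eq_pencil}) we have $\cB_\alpha^{-1}[1]\in\langle\cO_X,\cB_\alpha\rangle$.

(ii) The integral transform whose kernel is the structure sheaf of the diagonal is the identity. By Proposition \ref{prop_hhl}, any $G$ is then in the class generated by the objects $\RG(G\otimes\Theta_a)\otimes\Theta_b$. If $G$ is positive, such an object is in $\langle\Theta_b\rangle$.

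(iii) Let $G$, $G'$ be positive. The sheaf $\varphi_{m*}\Theta_a$ is a summand of some $\varphi_{k*}\cO_X$, so $\varphi_m^*G$ is positive by the projection formula; the same holds for $\varphi_m^*G'$. Applying (ii) to $\varphi_m^*G'$, we see that $\varphi_m^*G\otimes\varphi_m^*G'$ is acyclic. Hence $G\otimes G'\otimes\varphi_{m*}\cO_X$ is acyclic for all $m$, and $G\otimes G'$ is positive.
\end{proof}

Let $\mathcal I$ be the ideal of the diagonal in $X\times X$, and let $\cM$ be the exact functor $\cM(F)\doteq\mathrm Rp_{2*}(p_1^*F\otimes\mathcal I)$. There is a distinguished triangle
$$
\cM(F)\longrightarrow\RG(F)\otimes\cO_X\longrightarrow F\longrightarrow\cM(F)[1].
$$
So $\cM(F)$ is the kernel of the evaluation map when $F$ is a globally generated acyclic sheaf. In particular $\cM(\cO_X)=0$ and $\cM(\cB_\alpha)\simeq\cB_\alpha^{-1}$. The triangle shows that
\begin{equation}\label{eq_kernel}
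\cM(F)\in\langle\cO_X,F[-1]\rangle\quad\text{for $F$ acyclic.}
\end{equation}
Moreover, by the projection formula,
\begin{equation}\label{eq_symmetry}
\RG(\cM(F)\otimes G)\simeq\RG\big((F\boxtimes G)\otimes\mathcal I\big)\simeq\RG(F\otimes\cM(G)).
\end{equation}

We now introduce two classes. In their definitions $\alpha$ ranges over $\Phi^+$, $\cN$ over the nef line bundles, $G$ over the positive objects, and $H$ over the objects such that $H\otimes\cZ$ is positive and $H[2]$ is acyclic:
$$
\fD\doteq\big\langle\,\cO_X,\ \cB_\alpha^{-1}[1],\ G[1],\ H[2]\,\big\rangle,\qquad
\fE\doteq\big\langle\,\cZ_\alpha\otimes\cN,\ \cZ\otimes G,\ G[1]\,\big\rangle .
$$
All objects of $\fD$ are acyclic. By (\ref{eq_summand}), $\fE$ contains all ample line bundles.

\begin{proposition}\label{prop_inclusion}
We have $\fE\subseteq\fD$.
\end{proposition}

\begin{proof}
The objects $G[1]$ are in $\fD$ by definition. We treat the other generators in three steps.

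\medskip
$\bullet$ \emph{The bundles $\cZ$ and $\cZ_\alpha$.} Take the tensor product of the resolutions (\ref{eq_pencil}) over all $\beta\in\Phi^+$, or over all $\beta\neq\alpha$. We get a resolution of $\cZ$, respectively of $\cZ_\alpha$, whose $i$--th term is a direct sum of bundles $\cB_I^{-1}\doteq\bigotimes_{\beta\in I}\cB_\beta^{-1}$, with $I\subseteq\Phi^+$ and $|I|=i$. For $i\leq1$ the object $\cB_I^{-1}[i]$ is a generator of $\fD$. For $i\geq2$ it is acyclic by Lemma \ref{lem_positive}, and $\cB_I^{-1}\otimes\cZ$ is nef; so it has the form $H[2]$. Hence $\cZ,\cZ_\alpha\in\fD$.

\medskip
$\bullet$ \emph{The bundles $\cZ_\alpha\otimes\cN$.} Let $\cN=\cO(N)$ with $N$ a lattice $\Phi$--polytope. Consider the complex
$$
C:\quad\bigoplus_J\cO(J+Z_\alpha)\longrightarrow\cO(N+Z_\alpha)
$$
in degrees $-1,0$, where $J$ ranges over the points and segments of Lemma \ref{lem_cover}(i). By that lemma, the differential of $C_x$ is surjective for all $x\in E$. By Remark \ref{rem_test}, $C[-1]$ is positive, so $C\in\fD$. The left term of $C$ is a direct sum of copies of $\cZ_\alpha$ and $\cZ$, and $\cO(N+Z_\alpha)$ is an extension of $C$ by this term. Hence it is in $\fD$.

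\medskip
$\bullet$ \emph{The objects $\cZ\otimes G$.} By Lemma \ref{lem_positive}(ii) we may assume $G=\Theta_a$. Let $\cZ\otimes\Theta_a=\cO(N)$ as in Lemma \ref{lem_round}, and let $Y\doteq N\cap R=(a+Z)\cap R$. Consider the complex
$$
C:\quad\bigoplus_{\substack{\alpha\in\Phi^+\\ y,\,y+\alpha\in Y}}\cO(\{y\})\cap\cO(\{y+\alpha\})\longrightarrow\bigoplus_{y\in Y}\cO(\{y\})\longrightarrow\cO(N)
$$
in degrees $-2,-1,0$. The first map is the difference of the two inclusions, and the second is the sum of the inclusions. We have
$$
\cO(\{y\})\cap\cO(\{y+\alpha\})=\cO(\{y+\alpha\})\otimes\cB_\alpha^{-1}\simeq\cB_\alpha^{-1}.
$$
So $C$ is acyclic and $\cO(N)\in\langle\cO_X,\cB_\alpha^{-1}[1],C\rangle$, with $\alpha$ varying. It remains to show that $C[-2]\otimes\cZ$ is positive, since then $C$ has the form $H[2]$.

The terms of $C\otimes\cZ$ are attached to the polytopes
$$
y+\alpha+Z_\alpha=(y+Z)\cap(y+\alpha+Z),\qquad y+Z,\qquad N+Z .
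$$
If $x\notin N+Z$ then $(C\otimes\cZ)_x=0$. If $x\in N+Z$ then $(C\otimes\cZ)_x$ is the augmented chain complex of the adjacency graph on $Y\cap(x-Z)$. This graph is non--empty by Lemma \ref{lem_cover}(ii) and connected by Proposition \ref{prop_connected}. So in all cases $(C\otimes\cZ)_x$ has cohomology only in degree $-2$, and we conclude by Remark \ref{rem_test}.
\end{proof}

Set $\Psi_\cA(F)\doteq\cM(F)\otimes\cA$ for a line bundle $\cA$.

\begin{proposition}\label{prop_stable}
If $\cA$ is ample then $\Psi_\cA(\fD)\subseteq\fE$. In particular $\fE$ is stable under $\Psi_\cA$.
\end{proposition}

\begin{proof}
Write $\cA=\cZ\otimes\cN$ with $\cN$ nef. It suffices to consider a generator $F$ of $\fD$. We have $\Psi_\cA(\cO_X)=0$. For the other generators, (\ref{eq_kernel}) gives $\Psi_\cA(F)\in\langle\cA,F[-1]\otimes\cA\rangle$. For $F=\cB_\alpha^{-1}[1]$, $G[1]$ and $H[2]$, the object $F[-1]\otimes\cA$ is, respectively,
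$$
\cZ_\alpha\otimes\cN,\qquad\cZ\otimes(G\otimes\cN),\qquad(H\otimes\cZ\otimes\cN)[1].
$$
These are generators of $\fE$ by Lemma \ref{lem_positive}. The last claim follows from Proposition \ref{prop_inclusion}.
\end{proof}

\begin{proposition}\label{prop_nef}
Let $\cN$ be a nef line bundle.
\begin{itemize}
\item[(i)] The objects $\cM(\cN)\otimes\cZ$ and $\cM(\cN)[1]$ are positive.
\item[(ii)] $\cM(\cN)\otimes F$ is acyclic for all $F\in\fE$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cN=\cO(N)$ with $N$ a lattice $\Phi$--polytope. Then $\cM(\cN)$ is represented by the complex $\bigoplus_{y\in N\cap R}\cO(\{y\})\to\cO(N)$ in degrees $0,1$.

(i) The first claim follows from Lemma \ref{lem_cover}(ii) and Remark \ref{rem_test}. The second follows from $\cM(\cN)[1]\in\langle\cO_X,\cN\rangle$.

(ii) We may assume that $F$ is a generator. For $F=\cZ\otimes G$ and $F=G[1]$ we use (i) and Lemma \ref{lem_positive}(iii). The remaining generators are the bundles $F=\cO(P)$ with $P$ as in Proposition \ref{prop_partition}. Here $F$ and $\cN\otimes F$ are nef, so the only possible higher cohomology of $\cM(\cN)\otimes F$ is the cokernel of $H^0(\cN)\otimes H^0(F)\to H^0(\cN\otimes F)$. This cokernel vanishes by that proposition.
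\end{proof}

\section{Application to the section rings}\label{sec_application}

\begin{proof}[Proof of Theorem \ref{thm_koszul}]
Let $\Psi\doteq\Psi_\cL$ and $F_j\doteq\Psi^j(\cN)$ for $j\geq0$. For any object $F$ and any $j\geq1$, the symmetry (\ref{eq_symmetry}) gives
$$
\RG(\cM(F_j)\otimes F)\simeq\RG(F_j\otimes\cM(F))=\RG(\cM(F_{j-1})\otimes\Psi(F)).
$$
By iteration, $\RG(\cM(F_j)\otimes\cL^t)\simeq\RG(\cM(\cN)\otimes\Psi^j(\cL^t))$. For $t\geq1$ we have $\cL^t\in\fE$, hence $\Psi^j(\cL^t)\in\fE$ by Proposition \ref{prop_stable}. So Proposition \ref{prop_nef}(ii) shows that
\begin{equation}\label{eq_vanishing}
\cM(F_j)\otimes\cL^t\text{ is acyclic for all $j\geq0$ and $t\geq1$.}
\end{equation}

We show by induction that each $F_j$ is an acyclic, globally generated sheaf. The sheaf $F_0=\cN$ is acyclic. Suppose that $F_j$ is an acyclic sheaf. The cohomology sheaves of $\cM(F_j)$ are the kernel and the cokernel of $H^0(F_j)\otimes\cO_X\to F_j$, in degrees $0$ and $1$. For $t$ large, (\ref{eq_vanishing}) and Serre's theorems force the cokernel to be zero. So $F_j$ is globally generated and $F_{j+1}$ is a sheaf, which is acyclic by (\ref{eq_vanishing}) with $t=1$.

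We thus have exact sequences of sheaves
$$
0\longrightarrow F_{j+1}\otimes\cL^{t-1}\longrightarrow H^0(F_j)\otimes\cL^t\longrightarrow F_j\otimes\cL^t\longrightarrow0 .
$$
For $t\geq1$ they are exact on global sections by (\ref{eq_vanishing}). For $t=0$ the right hand map is bijective on global sections. Setting $S_j\doteq\bigoplus_{t\geq0}H^0(F_j\otimes\cL^t)$, we obtain exact sequences of graded $S(\cL)$--modules
$$
0\longrightarrow S_{j+1}(-1)\longrightarrow H^0(F_j)\otimes S(\cL)\longrightarrow S_j\longrightarrow0 .
$$
Splicing them gives a linear resolution of $S_0=S(\cL,\cN)$. Finally, $S(\cL,\cL)(-1)$ is the ideal of the elements of positive degree in $S(\cL)$. So the case $\cN=\cL$ gives a linear resolution of $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_partitions}]
Let $\cL=\cO(P)$ and $\cN=\cO(N)$, and let $T$ be the polynomial ring with one variable for each point of $P\cap R$. Since $S(\cL)$ is Koszul, it is the quotient of $T$ by an ideal generated by quadrics. Since $S(\cL,\cN)$ has a linear resolution, the map $H^0(\cN)\otimes T\to S(\cL,\cN)$ is surjective, and its kernel is generated by its elements of degree one together with the products of $H^0(\cN)$ by these quadrics.

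The monomials of $H^0(\cN)\otimes T$ are the partitions, up to the order of the summands in $P$, and a partition of $\gamma$ maps to $t^\gamma$. So surjectivity gives the first claim. The generators of the kernel may be taken to be differences of monomials, and their multiples by monomials are differences of partitions related by an exchange. Hence the quotient has the classes of partitions modulo exchanges as a basis, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Np}]
Let $M\doteq\cM(\cL)$. By the criterion of Green and Lazarsfeld (see \cite[\S3]{hss}), it suffices to show that $H^1(M^{\otimes q}\otimes\cL^t)=0$ for $1\leq q\leq p+1$ and $t\geq1$. By (\ref{eq_summand}) we can write $\cL^t=\cZ^p\otimes\cN$ with $\cN$ nef. For $q\leq p$ the bundle
$$
M^{\otimes q}\otimes\cL^t=(M\otimes\cZ)^{\otimes q}\otimes\cZ^{p-q}\otimes\cN
$$
is positive by Proposition \ref{prop_nef}(i) and Lemma \ref{lem_positive}.

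For $q=p+1$ we prove a more general statement: if each of $U_0,\ldots,U_p$ is either $M$ or one of the bundles $\cB_\alpha^{-1}$, then
$$
U\doteq U_0\otimes\cdots\otimes U_p\otimes\cZ^p\otimes\cN
$$
is acyclic. Notice that $U_i\otimes\cZ$ and $U_i[1]$ are positive for all $i$. We use induction on the number of factors equal to $M$.

Suppose that there are none, so that $U_i=\cB_{\alpha_i}^{-1}$. If the roots $\alpha_i$ are not all equal, each of them occurs at most $p$ times and $U$ is nef. If they all equal $\alpha$, then $U\simeq\cM(\cB_\alpha)\otimes\cZ_\alpha^p\otimes\cN$, which is acyclic by Proposition \ref{prop_nef}(ii).

Now suppose $U_0=M$. Since $\cL\in\fD$, by (\ref{eq_kernel}) and $\cM(\cO_X)=0$ we have
$$
M\in\big\langle\,\cB_\alpha^{-1},\ G,\ H[1]\,\big\rangle,
$$
with $\alpha$, $G$ and $H$ as in the definition of $\fD$. It suffices to check that $U$ becomes acyclic when $U_0$ is replaced by one of these generators. For $\cB_\alpha^{-1}$ this is the inductive hypothesis. For $G$ and for $H[1]$ we obtain, respectively,
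$$
G\otimes\bigotimes_{i=1}^p(U_i\otimes\cZ)\otimes\cN
\qquad\text{and}\qquad
(H\otimes\cZ)\otimes U_1[1]\otimes\bigotimes_{i=2}^p(U_i\otimes\cZ)\otimes\cN .
$$
Both are tensor products of positive objects, hence acyclic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arapura} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. 121 (2004).

\bibitem{bogvad} R. B\o gvad, \emph{Some homogeneous coordinate rings that are Koszul algebras}, arXiv:alg-geom/9501011.

\bibitem{bgt} W. Bruns, J. Gubeladze, N. V. Trung, \emph{Normal polytopes, triangulations, and Koszul algebras}, J. Reine Angew. Math. 485 (1997).

\bibitem{chirivi} R. Chiriv\`\i, \emph{Root polytope and partitions}, arXiv:1210.8379.

\bibitem{ckm} R. Chiriv\`\i, S. Kumar, A. Maffei, \emph{Components of $V(\rho)\otimes V(\rho)$}, Transform. Groups 22 (2017).

\bibitem{cls} D. Cox, J. Little, H. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics 124, Amer. Math. Soc., 2011.

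\bibitem{cll} J. Curtis, T. Le, C. Lowen, \emph{On smooth combinatorial products of simplices}, arXiv:2609.25181.

\bibitem{gs} Q. R. Gashi, T. Schedler, \emph{Normality and quadraticity for special ample line bundles on toric varieties arising from root systems}, arXiv:1102.4083.

\bibitem{hhl} A. Hanlon, J. Hicks, O. Lazarev, \emph{Resolutions of toric subvarieties by line bundles and applications}, Forum Math. Pi 12 (2024), arXiv:2303.03763.

\bibitem{hering} M. Hering, \emph{Multigraded regularity and the Koszul property}, arXiv:0712.2251.

\bibitem{hss} M. Hering, H. Schenck, G. G. Smith, \emph{Syzygies, multigraded regularity and toric varieties}, Compos. Math. 142 (2006), arXiv:math/0502240.

\bibitem{oda} T. Oda, \emph{Problems on Minkowski sums of convex lattice polytopes}, arXiv:0812.1418.

\bibitem{pareschi} G. Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. 13 (2000).

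\bibitem{pp} G. Pareschi, M. Popa, \emph{Regularity on abelian varieties III: relationship with generic vanishing and applications}, Clay Math. Proc. 14 (2011).

\bibitem{payne} S. Payne, \emph{Lattice polytopes cut out by root systems and the Koszul property}, Adv. Math. 220 (2009).

\bibitem{procesi} C. Procesi, \emph{The toric variety associated to Weyl chambers}, in \emph{Mots}, Herm\`es, Paris, 1990.

\bibitem{sturmfels} B. Sturmfels, \emph{Gr\"obner bases and convex polytopes}, University Lecture Series 8, Amer. Math. Soc., 1996.

\bibitem{thomsen} J. F. Thomsen, \emph{Frobenius direct images of line bundles on toric varieties}, J. Algebra 226 (2000).

\end{thebibliography}

\end{document}
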